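\documentclass[12pt]{article}
\usepackage{amsmath, amsfonts, amssymb, amsthm, times}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\Dom}{\mathbb{D}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\title{The derivative of self-intersection local time as a drift: stochastic quantization of the three-dimensional Edwards model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct the equilibrium motion of a random string in $\R^d$, $d\le 3$, which is repelled from itself by the derivative of its self-intersection local time. For every positive coupling constant, the stationary solutions of the mollified stochastic heat equations converge in law, without counterterms, to a reversible and ergodic Markov process which does not depend on the mollifier. The main step is to show that Westwater's polymer measure is equivalent to a log-concave measure whose approximations are locally nondeterministic.
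\end{abstract}

{\bf Key words:} Intersection local time, Edwards model, Random string, Stochastic quantization, Local nondeterminism.

{\bf AMS Subject classification:} 60H17, 60J55, 60J46, 82D60

\section{Introduction}

Edwards \cite{Edw} described a polymer in a good solvent by the formal measure on paths $u:[0,1]\to\R^d$
\begin{equation}\label{edwards}
\mu(du)=Z^{-1}e^{-g\alpha(u)}\,\PP(du),\qquad \alpha(u)=\int_0^1\!\int_0^y\delta(u(y)-u(x))\,dx\,dy,
\end{equation}
where $\PP$ is Wiener measure and $g>0$. For $d=2$, Varadhan \cite{Var} gave a meaning to \eqref{edwards} by centering $\alpha$. For $d=3$ the measure was constructed by Westwater \cite{W1}, and again by Bolthausen \cite{B1,B2}. In this case it is singular with respect to $\PP$ \cite{W3}.

The motion of such a polymer is modeled by the Rouse equation with excluded volume \cite[Ch.~4]{DE},
\begin{equation}\label{formal}
\partial_t u(t,x)=\partial_x^2u(t,x)-g\int_0^1\delta'\big(u(t,x)-u(t,y)\big)\,dy+\sqrt2\,\dot W(t,x).
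\end{equation}
Here $\delta'$ is the gradient of $\delta$ and $\dot W$ is space-time white noise. This is the Langevin, or stochastic quantization, equation of \eqref{edwards}. At $g=0$ it is the random string of \cite{Fun}. Its force is a derivative of self-intersection local time, of the kind introduced by Rosen \cite{Ros} and studied for fractional Brownian motion by Jung and Markowsky \cite{JM}.

Diffusions which leave $\mu$ invariant were obtained from Dirichlet forms in \cite{AHRZ} for $d=2$, and by Albeverio, Kusuoka, Liang and Nakashima \cite{AKLN} for $d=3$; see \cite{BFS,BFSS} for fractional versions with $Hd\le1$. These are perturbations of an Ornstein--Uhlenbeck process on path space, rather than of the heat equation, and they are defined by closing a form. To our knowledge, convergence of the regularized equations in three dimensions has not been shown for either kind of dynamics.

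Two general theories come close to \eqref{formal}. The heat equation with a local distributional drift $b(u)$ is well posed in the strong sense for $b$ of regularity above $-1$ \cite{ABLM}, and in the weak sense above $-3/2$ \cite{BM}. The force in \eqref{formal} is nonlocal, and it scales like a drift of regularity $1-d$, which is $-2$ when $d=3$. Secondly, Langevin dynamics are stable under weak convergence of log-concave invariant measures \cite{ASZ}, and under certain bounded perturbations of such measures \cite{BZ,GW}. The approximations of $\alpha$, however, are neither uniformly bounded nor uniformly semiconvex.

In this paper we construct the stationary solution of \eqref{formal} for all $d\le3$ and $g>0$. The idea we take from \cite{JM} is the Fourier estimate, in the appendix there, for the moments of an intersection local time over a square which touches the diagonal at one corner (it extends an argument of \cite{Ros}). That estimate uses nothing about the process except a bound of local nondeterminism type \cite{Ber} on its characteristic function, and it tolerates an index $H$ larger than $1/2$. We apply it to a non-Gaussian measure. We smooth the interaction on each dyadic square at a length slightly below the Brownian scale of that square. The smoothed interactions define a log-concave measure which is locally nondeterministic with an index slightly above $1/2$. The moment estimate then shows that the rest of the interaction converges, uniformly outside sets of small capacity.

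To state the results, fix $d\in\{1,2,3\}$ and $g>0$, and let $\Omega=\{u\in C([0,1];\R^d):u(0)=0\}$. Let $f$ be an even Schwartz probability density on $\R^d$. For $0<\eps\le 1$ put $f_\eps(z)=\eps^{-d}f(z/\eps)$. We also allow a gap $a_\eps\ge0$ around the diagonal, with $a_\eps\to0$; the main case is $a_\eps\equiv0$. With $\DD_\eps=\{(x,y)\in[0,1]^2:y-x>a_\eps\}$, set
\begin{equation}
\alpha_\eps(u)=\iint_{\DD_\eps}f_\eps(u(y)-u(x))\,dx\,dy,\qquad \mu_\eps\propto e^{-g\alpha_\eps}\,\PP .
\end{equation}

\begin{proposition}\label{static}
As $\eps\to0$, $\mu_\eps$ converges weakly on $\Omega$ to a measure $\mu$ which does not depend on $f$ or $(a_\eps)$. We have
$$\mu=Z^{-1}e^{-R}\,\nu,$$
where $\nu$ is a log-concave probability measure and $R,\,e^{-R}\in L^p(\nu)$ for all $p<\infty$. Moreover, $\mu$ is quasi-invariant under every Cameron--Martin shift.
\end{proposition}

Since $a_\eps$ may tend to $0$ as slowly as we please, $\mu$ is the polymer measure as defined in \cite{B1,B2}. The new point is its structure. A singular reference measure was used in a similar spirit for the $\Phi^4_3$ measure in \cite{BG}.

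The regularized form of \eqref{formal} is
\begin{equation}\label{spde}
\partial_t u=\partial_x^2u-g\int_0^1 1_{\{|x-y|>a_\eps\}}f_\eps'\big(u(t,x)-u(t,y)\big)\,dy+\sqrt2\,\dot W,
\end{equation}
with $u(t,0)=\partial_xu(t,1)=0$. Let $(e_j)$ be an orthonormal basis of $L^2=L^2([0,1];\R^d)$ made of eigenfunctions of $-\partial_x^2$ with these boundary conditions. We write the eigenvalues as $\lambda_j^2$, so that $1<\lambda_1\le\lambda_2\le\cdots$ and $\lambda_j\asymp j$. Let $\CC$ be the class of $C_b^\infty$ functions of finitely many of the variables $\langle u,e_j\rangle$, and let $\nabla$ be the gradient in $L^2$.

The force in \eqref{spde} is $-g\nabla\alpha_\eps$, which is bounded and Lipschitz on $L^2$. It is standard \cite[Ch.~12]{DZ} that \eqref{spde} is then well posed, that $\mu_\eps$ is reversible, and that the associated Dirichlet form $\EE_\eps$ is the closure of $\int|\nabla F|^2d\mu_\eps$, $F\in\CC$. Let $u^\eps$ be the stationary solution and $W^\eps$ its noise. By a test function we mean $\varphi\in C^2([0,1];\R^d)$ with $\varphi(0)=\varphi'(1)=0$. For such $\varphi$,
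\begin{equation}\label{weak}
\langle u^\eps_t-u^\eps_0,\varphi\rangle=\int_0^t\langle u^\eps_s,\varphi''\rangle\,ds+A^\eps_t(\varphi)+\sqrt2\,W^\eps_t(\varphi),
\end{equation}
where
$$A_t^\eps(\varphi)=-g\int_0^t\!\iint_{\DD_\eps}f_\eps'\big(u^\eps_s(y)-u^\eps_s(x)\big)\cdot\big(\varphi(y)-\varphi(x)\big)\,dx\,dy\,ds .$$
Our main result is the following.

\begin{theorem}\label{main}
Let $d\le3$ and $g>0$.
\begin{itemize}
\item[(i)] The form $\int|\nabla F|^2d\mu$, $F\in\CC$, is closable in $L^2(\mu)$. Its closure $\EE$ vanishes only on constants.
\item[(ii)] As $\eps\to0$, $u^\eps$ converges in law in $C([0,\infty)\times[0,1];\R^d)$ to the stationary Markov process $u$ with invariant measure $\mu$ and Dirichlet form $\EE$. This process is reversible and ergodic, and its law does not depend on $f$ or $(a_\eps)$. It is locally H\"older continuous of any order below $1/4$ in $t$ and below $1/2$ in $x$.
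\item[(iii)] There is a cylindrical Wiener process $W$ in the filtration of $u$ such that, jointly for any finite set of test functions,
$$\big(u^\eps,W^\eps(\varphi),A^\eps(\varphi)\big)\longrightarrow\big(u,W(\varphi),A(\varphi)\big)\quad\text{in law}.$$
The limit satisfies \eqref{weak}. The process $A(\varphi)$ is continuous and has zero quadratic variation: $\E[(A_{t+h}(\varphi)-A_t(\varphi))^2]=o(h)$, uniformly in $t$.
\end{itemize}
\end{theorem}

A rapidly oscillating potential can slow a diffusion down even when the invariant measures converge, as happens in homogenization. Part (iii) says that this does not occur here. The theorem concerns convergence in law from equilibrium, and we do not prove the following pathwise statement.

\vspace{12pt}
\noindent{\bf Conjecture:} {\it For a fixed initial condition in $\Omega$ and a fixed noise, the solutions of \eqref{spde} converge in probability as $\eps\to0$.}
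\vspace{12pt}

Section 2 contains the proofs of Proposition \ref{static} and Theorem \ref{main}. In the appendix we show that the diffusions of \cite{AHRZ,AKLN} are also limits of regularized equations, and we comment on the conjecture.

\section{Proofs}

Constants $C$ may depend on $g$ and on displayed indices, but never on $\eps$. We write $\nu(F)$ for $\int F\,d\nu$. A function on $\Omega$ is called smooth if it has bounded Fr\'echet derivatives of all positive orders.

For $k$ in the Cameron--Martin space, let $|k|=\|k'\|_{L^2}$ and $\xi(k)=\int k'\cdot du$, and let $\partial_k$ be the derivative in the direction $k$. The vectors $h_j=e_j/\lambda_j$ form an orthonormal basis of this space. The coordinates $\xi_j=\xi(h_j)=\lambda_j\langle u,e_j\rangle$ are independent standard Gaussians under $\PP$. With $\partial_j=\partial_{h_j}$, put
$$\Pi_mu=\sum_{j\le m}\xi_jh_j,\qquad |DF|^2=\sum_j(\partial_jF)^2,\qquad |D^{>m}F|^2=\sum_{j>m}(\partial_jF)^2 .$$
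Note that $|\nabla F|^2=\sum_j\lambda_j^2(\partial_jF)^2\ge|DF|^2$.

We begin by splitting the interaction. Let $\II_n$ be the set of dyadic subintervals of $[0,1]$ of length $2^{-n}$, which we say have level $n$. Let $I^-$ and $I^+$ be the two halves of $I$, and let $\gamma_\eta$ be the centered Gaussian density on $\R^d$ with covariance $\eta^2\mathrm{Id}$. Define
$$J_I^\eta(u)=\iint_{(I^-\times I^+)\cap\DD_\eps}(f_\eps*\gamma_\eta)(u(y)-u(x))\,dx\,dy,$$
and define $J_I$ in the same way with $f_\eps$ in place of $f_\eps*\gamma_\eta$. Then $\alpha_\eps=\sum_IJ_I$. The definition of $J^\eta_I$ also makes sense for $\eps=0$, with $f_0=\delta$ and $a_0=0$. For an integer $n_0$ to be chosen, set
$$U_I=gJ_I^{\eta},\quad \eta=|I|^{0.51},\quad\text{if $I$ has level at least $n_0$},$$
and $U_I=0$ otherwise. Each $U_I$ is a nonnegative even function of the increments of $u$ on $I$. The derivatives of order $j$ of $f_\eps*\gamma_\eta$ are bounded by $C_j\eta^{-d-j}$. Hence, for all $j\ge0$,
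\begin{equation}\label{adm}
|\partial_{k_1}\cdots\partial_{k_j}U_I|\le C_j|I|^{\theta}\prod_{i=1}^j\frac{\osc_Ik_i}{|I|^{H}},\qquad\text{with }\theta=0.47,\ H=0.51.
\end{equation}

By the Cauchy--Schwarz inequality,
\begin{equation}\label{osc}
\sum_{I\in\II_n}|I|^{-1}(\osc_Ik)^2\le|k|^2 .
\end{equation}
We also have $(\osc_Ik)^2\le C\|k\|_{L^2(I)}\|k'\|_{L^2(I)}$. If $\Pi_mk=0$ then $\|k\|_{L^2}\le Cm^{-1}|k|$, so the left side of \eqref{osc} is at most $C2^nm^{-1}|k|^2$. Writing $V_n=\sum_{I\in\II_n}U_I$, we obtain
\begin{equation}\label{level}
|DV_n|\le C2^{0.04n},\qquad|\partial_k\partial_{\tilde k}V_n|\le C2^{-0.45n}|k||\tilde k|,
\end{equation}
and the second bound gains a factor $C(2^n/m)^{1/2}$ when $\Pi_m\tilde k=0$.

By a \emph{reference measure} we mean a probability measure $\nu\propto e^{-V}\PP$ with $V=\sum_nc_nV_n$ and $c_n\in[0,1]$. When $\eps=0$ we require the sum to be finite. When $\eps>0$ the derivatives of $U_I$ are $O(|I|^2)$, with constants depending on $\eps$. So $V$ is bounded and smooth in either case. Summing \eqref{level} over $n$, we may fix $n_0$, independently of $\eps$, $f$ and $a_\eps$, so that
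\begin{equation}\label{hess}
|\partial_k\partial_{\tilde k}V|\le\tfrac12|k||\tilde k|,\qquad
|\partial_k\partial_{\tilde k}V|\le Cm^{-0.45}|k||\tilde k|\quad\text{if }\Pi_m\tilde k=0 .
\end{equation}
For $\eps>0$, let $\nu_\eps$ be the reference measure with all $c_n=1$.

The first lemma collects the consequences of \eqref{hess}. Part (iv) is a covariance estimate of the type used in the two-scale method of \cite{GOVW}. We write $E_m$, $\Var_m$ and $\Cov_m$ for conditional expectation, variance and covariance under $\nu$ given $\xi_1,\dots,\xi_m$.

\begin{lemma}\label{convex}
Let $\nu$ be a reference measure and let $F$ be smooth.
\begin{itemize}
\item[(i)] $\Var_mF\le2E_m|D^{>m}F|^2$ for all $m\ge0$. Also $\|\xi(k)\|_{L^p(\nu)}\le C_p|k|$.
\item[(ii)] With $B_k=\xi(k)+\partial_kV$, we have $\nu(\partial_kF)=\nu(FB_k)$, $\nu(B_k^2)\le\frac32|k|^2$ and $\nu(e^{tB_k})\le e^{3t^2|k|^2/4}$.
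\item[(iii)] The vector $(\xi_1,\dots,\xi_m)$ has an even density $\rho$ with $\frac12\le-\mathrm{Hess}\log\rho\le\frac32$.
\item[(iv)] If $\Pi_mk=k$, then
\begin{equation}\label{comm}
|\partial_kE_mF-E_m\partial_kF|\le Cm^{-0.45}|k|\,\big(E_m|D^{>m}F|^2\big)^{1/2}.
\end{equation}
Consequently, for $F\in\CC$,
\begin{equation}\label{proj}
|\nabla E_mF|\le(1+Cm^{-0.45})\big(E_m|\nabla F|^2\big)^{1/2}.
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
We have $\Pi_Mu\to u$ uniformly, $\PP$-a.s. For the variance bound and for (iii) we may therefore replace $V$ by $V\circ\Pi_M$ and work in finite dimensions. By \eqref{hess}, the negative logarithm of the density then has Hessian between $\frac12$ and $\frac32$. The variance bound is the Brascamp--Lieb inequality \cite{BL}. The lower bound on the Hessian passes to marginals by Pr\'ekopa's theorem (see \cite{BL}). So does the upper bound, since the Hessian for the marginal is a conditional mean of the Hessian minus a covariance matrix. A Poincar\'e inequality bounds all moments of centered Lipschitz functions, and $\xi(k)$ is centered because $\nu$ is symmetric. This proves (i) and (iii).

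The identity in (ii) is Gaussian integration by parts. It gives
\begin{equation}\label{score}
\nu(B_k^{2j})=(2j-1)\,\nu(B_k^{2j-2}\,\partial_kB_k),\qquad\partial_kB_k=|k|^2+\partial_k^2V .
\end{equation}
Since $\partial_kB_k\le\frac32|k|^2$ and $B_k$ is odd, the two bounds follow.

Differentiation gives $\partial_kE_mF=E_m\partial_kF-\Cov_m(F,\partial_kV)$. Apply the Cauchy--Schwarz inequality, then (i) to both $F$ and $\partial_kV$, and then the second bound in \eqref{hess}. This yields \eqref{comm}. Finally, $|k|\le\lambda_m\|k\|_{L^2}$ and $|D^{>m}F|\le\lambda_m^{-1}|\nabla F|$, which gives \eqref{proj}.
\end{proof}

\begin{lemma}\label{nulimit}
As $\eps\to0$, $\nu_\eps$ converges weakly on $\Omega$ to a log-concave measure $\nu_0$ which does not depend on $f$ or $(a_\eps)$. For each $m$, the densities $\rho_\eps$ of $(\xi_1,\dots,\xi_m)$ converge locally uniformly to a positive continuous density $\rho_0$. The gradient $\nabla$ on $\CC$ is closable in $L^2(\nu_0)$, and $\Var_{\nu_0}F\le2\nu_0(|DF|^2)$ for $F\in\CC$.
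\end{lemma}

\begin{proof}
The family of all reference measures is tight, by Lemma \ref{convex}(i) and Kolmogorov's criterion. Fix $F\in\CC$ and let $m=\lceil2^{n/2}\rceil$, with $n$ so large that $F$ depends only on $\xi_1,\dots,\xi_m$. Under any reference measure,
$$|\Cov(F,V_n)|=|\Cov(F,E_mV_n)|\le\sqrt2\,\|F\|_\infty\,\nu(|DE_mV_n|^2)^{1/2}.$$
Each $\partial_jV_n$ is odd, so it is centered. By Lemma \ref{convex}(i) and \eqref{level}, its $L^2(\nu)$ norm is at most $C2^{-0.45n}$. Now \eqref{comm} and \eqref{level} give
$$|\Cov(F,V_n)|\le C\|F\|_\infty\big(m^{1/2}2^{-0.45n}+m^{-0.45}2^{0.04n}\big)\le C\|F\|_\infty2^{-n/6}.$$
The derivative of $\nu(F)$ with respect to $c_n$ is $-\Cov(F,V_n)$. Thus, if $\nu_{\eps,n}$ is the reference measure with $V=V_0+\dots+V_n$, then $\nu_{\eps,n}(F)$ converges as $n\to\infty$, uniformly in $\eps\in[0,1]$. For fixed $n$ we have $\nu_{\eps,n}\to\nu_{0,n}$ in total variation. Hence $\nu_\eps\to\nu_0:=\lim_n\nu_{0,n}$.

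By Lemma \ref{convex}(iii), the functions $\log\rho_\eps$ are locally bounded and equicontinuous. This gives the statement about densities, and log-concavity. The Poincar\'e inequality passes to the limit, as does the bound $|\nu(\partial_jF)|\le2\nu(F^2)^{1/2}$ for $F\in\CC$. The latter provides $B_j\in L^2(\nu_0)$ with $\nu_0(\partial_jF)=\nu_0(FB_j)$, and this integration by parts formula implies closability.
\end{proof}

We next prove the form of local nondeterminism that we need. It will be applied after rescaling, so we allow some freedom in $H$.

\begin{lemma}\label{lnd}
Let $(U_I)$ be any family which satisfies \eqref{adm} with $\theta=0.47$ and some $H\in[0.5,0.53]$, and whose sum $V$ is bounded and smooth. Let $\nu\propto e^{-V}\PP$. If $\Delta_1,\dots,\Delta_r$ are the increments of $u$ over non-overlapping intervals of lengths $\ell_1,\dots,\ell_r$, then for all $v_1,\dots,v_r\in\R^d$ and all $j$,
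\begin{equation}\label{cf}
\Big|\nu\Big(e^{i\sum_lv_l\cdot\Delta_l}\Big)\Big|\le C_j\Big(1+\max_l|v_l|\ell_l^H\Big)^{-j}.
\end{equation}
The constants depend only on those in \eqref{adm}.
\end{lemma}

\begin{proof}
Let $(v,\ell)$ attain the maximum, with $v\ne0$. Define $k$ by letting $k'=\ell^{H-1}v/|v|$ on the corresponding interval and $k'=0$ elsewhere. Then $|k|^2=\ell^{2H-1}\le1$, and $\osc_Ik\le\ell^{H-1}\min(\ell,|I|)\le|I|^H$ for every $I$. By \eqref{adm} and \eqref{osc}, for $j\ge2$,
$$|\partial_k^jV|\le C_j\sum_I|I|^{\theta-2H}(\osc_Ik)^2\le C_j\sum_n2^{-n(\theta+1-2H)}\le C_j .$$
So all the derivatives $\partial_k^jB_k$, $j\ge1$, are bounded, and \eqref{score} bounds all moments of $B_k$. The phase $\Theta=\sum_lv_l\cdot\Delta_l$ satisfies $\partial_k\Theta=|v|\ell^H$. Integrating by parts $j$ times, we get
$$(i|v|\ell^H)^j\,\nu(e^{i\Theta})=\nu\big(e^{i\Theta}\,(B_k-\partial_k)^j1\big).$$
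The function $(B_k-\partial_k)^j1$ is a polynomial in $B_k$ and its derivatives, so the right side is bounded by $C_j$.
\end{proof}

We can now run the moment argument of \cite{Ros,JM} under $\nu_\eps$.

\begin{lemma}\label{moments}
For all $\eps>0$, $\eta>0$, $p<\infty$ and dyadic $I$,
$$\|J_I\|_{L^p(\nu_\eps)}\le C_p|I|^{1/2},\qquad\|J_I-J_I^\eta\|_{L^p(\nu_\eps)}\le C_p|I|^{1/2}\big(\eta|I|^{-1/2}\big)^{1/4}.$$
\end{lemma}

\begin{proof}
Let $I\in\II_n$. Delete from $V$ the terms $U_K$ with $K\supseteq I$, and those with $K\subset I$ of level below $3n/2$. The sum of their suprema is at most
$$C\sum_l2^{-\theta l}+C\sum_{n\le l<3n/2}2^{l-n}2^{-\theta l}\le C,$$
because $\frac32(1-\theta)<1$. The deletion therefore changes the measure by a factor which is bounded above and below. Afterwards, the increments on $I$ are independent of all other increments.

Map $I$ onto $[0,1]$ by Brownian scaling. An interval $K\subset I$ of level $l\ge3n/2$ becomes an interval $\tilde K$ of level $l-n\ge l/3$. The quantity $|K|^{-1/2}\osc_Kk$ is unchanged by the scaling, while $|K|^{-0.01}\le|\tilde K|^{-0.03}$ and $|K|^\theta\le|\tilde K|^\theta$. The rescaled family thus satisfies \eqref{adm} with $H=0.53$ and the same constants. Its measure $\tilde\nu$ satisfies \eqref{cf}.

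After scaling, $J_I$ and $J_I-J_I^\eta$ both have the form $|I|^{2-d/2}X$ with
$$X=\iint_S\psi(u(y)-u(x))\,dx\,dy,\qquad S\subseteq[0,\tfrac12]\times[\tfrac12,1],$$
where $\psi$ is a Schwartz function and $|\hat\psi(q)|\le\beta\max(1,|q|)^{1/4}$. We may take $\beta=1$ in the first case. In the second we may take $\beta=(\eta|I|^{-1/2})^{1/4}$, since $1-e^{-s^2/2}\le s^{1/4}$. For even $p$, Fourier inversion gives
\begin{equation}\label{fourier}
\tilde\nu(X^p)\le\beta^p\int_{S^p}\int_{\R^{dp}}\prod_{l=1}^p\max(1,|q_l|)^{1/4}\,\Big|\tilde\nu\Big(e^{i\sum_lq_l\cdot(u(y_l)-u(x_l))}\Big)\Big|\,d\vec q\,d\vec x\,d\vec y .
\end{equation}

Fix an ordering of the $x_l$'s and of the $y_l$'s. Together with the point $\frac12$, they bound $p$ consecutive intervals to the left of $\frac12$, of lengths $b_l$, and $p$ to the right, of lengths $b_l'$. Let $v_l$ and $v'_l$ be the coefficients of the corresponding increments in the exponent. The $v_l$ are the partial sums of the $q$'s, taken in the order of the $x$'s. So the change of variables $\vec q\mapsto\vec v$ preserves volume, and each $q$ is a difference $v_l-v_{l-1}$, with $v_0=0$. It follows that
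$$\prod_l\max(1,|q_l|)^{1/4}\le\prod_l(1+|v_l|)^{1/2}.$$
The same holds for the $v_l'$. By \eqref{cf} with $j=4p$, the characteristic function in \eqref{fourier} is at most
$$C_p\prod_l(1+|v_l|b_l^H)^{-2}(1+|v'_l|(b'_l)^{H})^{-2}.$$
We separate the two families by the Cauchy--Schwarz inequality, and use
$$\int_{\R^d}(1+|v|)^{1/2}(1+|v|b^H)^{-4}\,dv\le Cb^{-7H/2},\qquad 0<b\le1,\ d\le3 .$$
The inner integral in \eqref{fourier} is then at most $C_p\prod_l(b_lb'_l)^{-7H/4}$. This is integrable because $7H/4<1$. Hence $\|X\|_{L^p(\tilde\nu)}\le C_p\beta$, and it remains to note that $|I|^{2-d/2}\le|I|^{1/2}$.
\end{proof}

For $\eps>0$ let $r_I=gJ_I-U_I$, and define
$$R_\eps=\sum_I\big(r_I-\nu_\eps(r_I)\big),\qquad Z_\eps=\nu_\eps(e^{-R_\eps}).$$
Then $\mu_\eps=Z_\eps^{-1}e^{-R_\eps}\nu_\eps$, and $Z_\eps\ge1$ by Jensen's inequality. Put $m_N=2^{100N}$.

\begin{lemma}\label{remainder}
For every $p<\infty$ we have $\nu_\eps(e^{-pR_\eps})\le C_p$. There are bounded functions $R_\eps^N$ of $\xi_1,\dots,\xi_{m_N}$, defined for $\eps\in[0,1]$ and $N\ge1$, with the following properties. They are Lipschitz on $L^2$ with constant $C2^{32N}$. For fixed $N$, $R^N_\eps\to R^N_0$ uniformly as $\eps\to0$. For $\eps>0$,
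\begin{equation}\label{rate}
\|R_\eps-R_\eps^N\|_{L^p(\nu_\eps)}\le C_p2^{-N/400}.
\end{equation}
The functions $R_0^N$ do not depend on $f$ or $(a_\eps)$.
\end{lemma}

\begin{proof}
All norms are taken under $\nu_\eps$. Lemma \ref{moments} gives
\begin{equation}\label{rI}
\|r_I\|_p\le C_p|I|^{1/2+1/400}.
\end{equation}
Let $\tilde r_I=\min(r_I,|I|^\theta)$. Since $J_I\ge0$, we have $|\tilde r_I|\le C|I|^\theta$. Also $0\le r_I-\tilde r_I\le|r_I|^{j+1}|I|^{-\theta j}$ for every $j$. As $\theta<1/2$, taking $j$ large gives
\begin{equation}\label{excess}
\|r_I-\tilde r_I\|_p\le C_p|I|^2 .
\end{equation}

We claim that $S_n=\sum_{I\in\II_n}(\tilde r_I-\nu_\eps(\tilde r_I))$ satisfies
\begin{equation}\label{bern}
\log\nu_\eps(e^{tS_n})\le Ct^22^{-n/200}\exp(C|t|2^{-\theta n}),\qquad t\in\R .
\end{equation}
The proof alternates products with bounded perturbations, the latter in the manner of \cite{HS}. For $K$ of level at most $n$, let $\nu_K$ be the law of the increments on $K$ under the weight $\exp(-\sum_{K'\subseteq K}U_{K'})$. Let $T_K$ be the sum of the $\tilde r_I$ with $I\in\II_n$ and $I\subseteq K$. With $T_K,T_K'$ independent copies under $\nu_K$, put
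$$M_K=\E[e^{t(T_K-T_K')}]=\E[\cosh(t(T_K-T_K'))].$$
If $K$ has level below $n$, the density of $\nu_K$ with respect to $\nu_{K^-}\otimes\nu_{K^+}$ is at most $\exp(C|K|^\theta)$. Let $\kappa_K=\exp(2C|K|^\theta)$. Since $\cosh-1\ge0$,
$$M_K\le1+\kappa_K(M_{K^-}M_{K^+}-1)\le(M_{K^-}M_{K^+})^{\kappa_K}.$$
The product of the $\kappa_K$ along any chain of nested intervals is bounded. Hence $\log M_{[0,1]}\le C\sum_{I\in\II_n}\log M_I$. For the same reason, $\nu_I$ is at most $C$ times the law of the increments on $I$ under $\nu_\eps$. So \eqref{rI} gives
$$M_I-1\le Ct^2|I|^{1+1/200}\exp(C|t||I|^\theta).$$
Finally $\nu_\eps(e^{tS_n})\le M_{[0,1]}$ by Jensen's inequality, and \eqref{bern} follows.

By \eqref{excess}, $R_\eps\ge\sum_nS_n-C$. We apply H\"older's inequality with exponents $p_n=c2^{n/400}$, where $\sum_np_n^{-1}=1$, and then \eqref{bern}:
$$\log\nu_\eps(e^{-pR_\eps})\le Cp+\sum_np_n^{-1}\log\nu_\eps(e^{-pp_nS_n})\le Cp+C_p\sum_np_n2^{-n/200}\le C_p .$$

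Taking $t=\pm2^{n/400}$ in \eqref{bern} gives $\|S_n\|_p\le C_p2^{-n/400}$. With \eqref{excess}, this shows that the levels above $N$ contribute at most $C_p2^{-N/400}$ to $R_\eps$ in $L^p$. Now let $\eta=2^{-8N}$ and
$$Q(u)=\sum_{n\le N}\sum_{I\in\II_n}\big(gJ_I^\eta(u)-U_I(u)\big),\qquad R_\eps^N=Q\circ\Pi_{m_N}-\nu_\eps(Q\circ\Pi_{m_N}).$$
By Lemma \ref{moments}, replacing $J_I$ by $J_I^\eta$ in these terms costs at most $C_p2^N\eta^{1/4}=C_p2^{-N}$. The function $Q$ is bounded, and it is Lipschitz on $L^2$ with constant $C\eta^{-4}=C2^{32N}$. By Lemma \ref{convex}(i), the $L^p$ norm of $\|u-\Pi_mu\|_{L^2}$ is at most $C_pm^{-1/2}$. So the projection costs at most $C_p2^{32N-50N}$. This proves \eqref{rate}. For fixed $N$, the function $Q$ converges uniformly as $\eps\to0$, and the centering constants converge by Lemma \ref{nulimit}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{static}]
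Letting $\eps\to0$ in the bound for $R_\eps^{N+1}-R_\eps^N$ given by \eqref{rate}, we find
$$\|R_0^{N+1}-R_0^N\|_{L^p(\nu_0)}\le C_p2^{-N/400}.$$
Thus $R_0=\lim_NR_0^N$ exists $\nu_0$-a.s. and in every $L^p(\nu_0)$, and \eqref{rate} holds for $\eps=0$ as well. By \eqref{rate} and Lemma \ref{nulimit}, the law of $(u,R_\eps)$ under $\nu_\eps$ converges to the law of $(u,R_0)$ under $\nu_0$. Lemma \ref{remainder} makes the variables $e^{-R_\eps}$ uniformly integrable, and gives $\nu_0(e^{-pR_0})\le C_p$. Therefore
$$Z_\eps\to Z_0:=\nu_0(e^{-R_0}),\qquad\mu_\eps\to\mu=\mu_0:=Z_0^{-1}e^{-R_0}\nu_0 .$$
This is the required representation, with $\nu=\nu_0$ and $R=R_0$.

Next let $F\ge0$ be bounded and continuous. The Cameron--Martin formula, \eqref{hess} and Lemma \ref{convex}(ii) give
$$\nu_\eps(F(\cdot-k))=\nu_\eps\Big(Fe^{-\xi(k)-|k|^2/2-V(\cdot+k)+V}\Big)\le\nu_\eps(Fe^{-B_k})\le e^{3|k|^2/2}\nu_\eps(F^2)^{1/2}.$$
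The inequality between the outer terms passes to $\nu_0$. So $\nu_0$ is quasi-invariant under the shift by $k$, and so is the equivalent measure $\mu$.
\end{proof}

We turn to the dynamics. The functions $R_\eps$ are too rough to be differentiated uniformly in $\eps$. However, \eqref{rate} holds for every $p$ with the same exponent, and this is enough to remove their oscillations at a small cost in energy. We write $\Dom(\pi)$ for the domain of the closure of $(\nabla,\CC)$ in $L^2(\pi)$, whenever this closure exists.

For $\eps\in[0,1]$ define
$$\psi_\eps^j=\min\Big(1,\big(2^{j/800}|R_\eps^{j+1}-R_\eps^j|-1\big)_+\Big),\qquad\chi_\eps^N=\prod_{j\ge N}(1-\psi_\eps^j).$$
Each $\psi^j_\eps$ is a Lipschitz function of finitely many coordinates, with $|\nabla\psi_\eps^j|\le C2^{33j}$. These coordinates have a density, so the gradient is defined almost everywhere, and it vanishes almost everywhere on $\{\psi^j_\eps=0\}$. By \eqref{rate} and Chebyshev's inequality, $\nu_\eps(\psi_\eps^j>0)\le C_q2^{-qj}$ for every $q$. The same holds under $\mu_\eps$, whose density is bounded in $L^2(\nu_\eps)$.

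It follows that the partial products of $\chi^N_\eps$ converge together with their gradients, in both $L^2(\nu_\eps)$ and $L^2(\mu_\eps)$. By mollification, each partial product is a limit of functions in $\CC$ in the same sense. For $\pi=\nu_\eps$ or $\pi=\mu_\eps$, we get
\begin{equation}\label{cut1}
\|1-\chi_\eps^N\|_{L^2(\pi)}+\|\nabla\chi_\eps^N\|_{L^2(\pi)}\le\delta_N,
\end{equation}
where $\delta_N=C2^{-N/800}$. Both $\chi_\eps^N$ and $\nabla\chi_\eps^N$ vanish unless $|R_\eps^{j+1}-R_\eps^j|\le2\cdot2^{-j/800}$ for all $j\ge N$. Hence, almost everywhere,
\begin{equation}\label{cut2}
|R_\eps-R_\eps^N|\le\delta_N\quad\text{wherever $\chi_\eps^N\ne0$ or $\nabla\chi_\eps^N\ne0$.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}(i)]
Let $F_n\in\CC$, with $F_n\to F$ and $\nabla F_n\to X$ in $L^2(\mu)$. Put $\chi=\chi_0^N$. By \eqref{cut2}, $d\nu_0/d\mu$ is bounded on $\{\chi\neq0\}$. The functions $\chi\arctan F_n$ lie in $\Dom(\nu_0)$. By dominated convergence, they converge in $L^2(\nu_0)$ together with their gradients. Since $\nabla$ is closable in $L^2(\nu_0)$, we get $\chi\arctan F\in\Dom(\nu_0)$ and
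$$\nabla(\chi\arctan F)=\frac{\chi X}{1+F^2}+(\arctan F)\nabla\chi .$$

If $F=0$, then $\chi_0^NX=0$ for every $N$, so $X=0$. This is closability. If $X=0$, the Poincar\'e inequality for $\nu_0$ and \eqref{cut1} give $\Var_{\nu_0}(\chi_0^N\arctan F)\le C\delta_N^2$. Letting $N\to\infty$ shows that $F$ is constant.
\end{proof}

The convergence of the dynamics rests on the next lemma. It is the lower bound in the definition of Mosco convergence \cite{Mos,KS}, for bounded functions.

\begin{lemma}\label{liminf}
Let $\eps\to0$ along a sequence. Suppose that $F_\eps\in\Dom(\mu_\eps)$, $|F_\eps|\le1$, and $F_\eps\mu_\eps\to F\mu$ weakly. If $\Lambda^2:=\liminf\EE_\eps(F_\eps)$ is finite, then $F\in\Dom(\mu)$ and $\EE(F)\le\Lambda^2$.
\end{lemma}

\begin{proof}
We may assume that $\EE_\eps(F_\eps)\to\Lambda^2$. Fix $N$ and put $G_\eps=F_\eps\chi_\eps^N$. For $\eps>0$ the function $R_\eps$ is bounded, so $G_\eps\in\Dom(\mu_\eps)=\Dom(\nu_\eps)$. Along a subsequence, $G_\eps\nu_\eps\to G\nu_0$ weakly for some $G$ with $|G|\le1$.

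By Lemma \ref{remainder}, the bounded continuous function $\min(e^{-R_0^j},K)$ approximates $e^{-R_\eps}$ in $L^1(\nu_\eps)$ to any given accuracy, provided $K$ and then $j$ are large and $\eps\ge0$ is small. Therefore $G_\eps\mu_\eps\to G\mu$ weakly as well. Now \eqref{cut1} gives
\begin{equation}\label{close}
\|F-G\chi_0^N\|_{L^1(\mu)}\le2\delta_N .
\end{equation}

Let $w=Z_0^{-1}e^{-R_0^N}$. This is a continuous function of $\xi_1,\dots,\xi_{m_N}$, bounded away from $0$ and $\infty$. By \eqref{cut1}, $\EE_\eps(G_\eps)^{1/2}\le\EE_\eps(F_\eps)^{1/2}+\delta_N$. By \eqref{cut2}, we have $w\le e^{\delta_N+o(1)}\,d\mu_\eps/d\nu_\eps$ wherever $\nabla G_\eps\ne0$. Hence
$$\limsup_{\eps\to0}\nu_\eps(w|\nabla G_\eps|^2)\le e^{\delta_N}(\Lambda+\delta_N)^2 .$$

Take $m\ge m_N$. Let $G_{\eps,m}=E_mG_\eps$, computed under $\nu_\eps$, and let $G_m=E_mG$, computed under $\nu_0$. We regard both as functions on $\R^m$. The inequality \eqref{proj} extends by closure, and gives
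$$\int_{\R^m}|\nabla G_{\eps,m}|^2w\rho_\eps\le(1+Cm^{-0.45})^2\,\nu_\eps(w|\nabla G_\eps|^2).$$
Recall that $\rho_\eps\to\rho_0>0$ locally uniformly. So $G_{\eps,m}$ is bounded in $H^1_{\rm loc}(\R^m)$, and testing against compactly supported functions identifies its weak limit as $G_m$. By weak lower semicontinuity,
$$\int_{\R^m}|\nabla G_m|^2w\rho_0\le(1+Cm^{-0.45})^2e^{\delta_N}(\Lambda+\delta_N)^2 .$$

The weight $w\rho_0$ is continuous, positive and integrable, and $|G_m|\le1$. By cutting off and mollifying, $G_m$ is a limit in the weighted $H^1$ norm of functions in $C_c^\infty(\R^m)$ bounded by $1$. We multiply these by $\chi_0^N$ and use \eqref{cut1} and \eqref{cut2} with $\eps=0$. This shows that $G_m\chi_0^N\in\Dom(\mu)$, with
$$\EE(G_m\chi_0^N)^{1/2}\le(1+Cm^{-0.45})e^{\delta_N}(\Lambda+\delta_N)+\delta_N .$$
As $m\to\infty$, $G_m\to G$ almost surely by martingale convergence. A closed form is lower semicontinuous, so
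$$\EE(G\chi_0^N)^{1/2}\le e^{\delta_N}(\Lambda+\delta_N)+\delta_N.$$
Let $N\to\infty$. The functions $G\chi_0^N$ are bounded by $1$, so they converge to $F$ in $L^2(\mu)$ by \eqref{close}. Lower semicontinuity now gives the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
The passage from Lemma \ref{liminf} to semigroups follows \cite{Mos,KS}. Let $L_\eps,L$ be the generators of $\EE_\eps,\EE$, and let $P_t^\eps,P_t$ be their semigroups. We say that $F_\eps\in L^2(\mu_\eps)$ converges \emph{strongly} to $F\in L^2(\mu)$ if
$$\inf_{G\in\CC}\Big(\|F-G\|_{L^2(\mu)}+\limsup_{\eps\to0}\|F_\eps-G\|_{L^2(\mu_\eps)}\Big)=0 .$$
This holds whenever $F_\eps\mu_\eps\to F\mu$ weakly and the $L^2$ norms converge.

Let $G\in\CC$ with $|G|\le1$. The function $F_\eps=(1-L_\eps)^{-1}G$ is bounded by $1$, and it minimizes
$$\Phi_\eps(F)=\EE_\eps(F)+\mu_\eps(F^2)-2\mu_\eps(FG).$$
Define $\Phi$ in the same way from $\EE$ and $\mu$. We have $\Phi_\eps\to\Phi$ on $\CC$, and $\CC$ is dense in $\Dom(\mu)$. So $\limsup\Phi_\eps(F_\eps)\le\min\Phi$.

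Every sequence $\eps\to0$ has a subsequence along which $F_\eps\mu_\eps\to F\mu$ weakly for some $F$. Along it, $\liminf\mu_\eps(F_\eps^2)\ge\mu(F^2)$, and $\liminf\EE_\eps(F_\eps)\ge\EE(F)$ by Lemma \ref{liminf}. It follows that $F$ minimizes $\Phi$ and that the norms converge. Thus $(1-L_\eps)^{-1}G\to(1-L)^{-1}G$ strongly.

Since the resolvents are contractions, they preserve strong convergence of arbitrary sequences. By the spectral theorem, $P_t^\eps$ is a norm limit of polynomials in $(1-L_\eps)^{-1}$, uniformly in $\eps$. So the semigroups preserve strong convergence too, as does multiplication by a function in $\CC$. Hence, for $G_0,\dots,G_r\in\CC$,
$$\mu_\eps\big(G_0P^\eps_{t_1}(G_1\cdots P^\eps_{t_r}G_r)\big)\to\mu\big(G_0P_{t_1}(G_1\cdots P_{t_r}G_r)\big).$$
This identifies the finite-dimensional distributions of any limit point of $u^\eps$.

For tightness we use time reversal, as in \cite{LZ}. Given a test function $\varphi$, put
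$$X^\eps_t=\langle u^\eps_t-u^\eps_0,\varphi\rangle,\qquad Y^\eps_t=\int_0^t\langle u^\eps_s,\varphi''\rangle\,ds+A_t^\eps(\varphi).$$
By \eqref{weak}, $X^\eps_t-Y^\eps_t=\sqrt2W^\eps_t(\varphi)$. By reversibility, $(X^\eps_t,Y^\eps_t)$ has the same law as $(-X^\eps_t,Y^\eps_t)$. So $X^\eps_t-Y^\eps_t$ and $X^\eps_t+Y^\eps_t$ are both centered Gaussian with variance $2t\|\varphi\|_{L^2}^2$. This gives
\begin{equation}\label{lz}
\|X^\eps_t\|_p+\|Y^\eps_t\|_p\le C_p\|\varphi\|_{L^2}\sqrt t,\qquad\E[(X_t^\eps)^2]+\E[(Y_t^\eps)^2]=2t\|\varphi\|_{L^2}^2 .
\end{equation}
The bound on $X^\eps_t$ extends to all $\varphi\in L^2$.

By Lemmas \ref{convex}(i) and \ref{remainder}, $\|u^\eps_t(x)-u^\eps_t(y)\|_p\le C_p|x-y|^{1/2}$. Compare $u^\eps_t(x)$ with its average over an interval of length $\ell$ containing $x$. With \eqref{lz}, this gives
$$\|u^\eps_t(x)-u^\eps_s(x)\|_p\le C_p\big(\ell^{1/2}+\ell^{-1/2}|t-s|^{1/2}\big).$$
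For $|t-s|\le1$ we take $\ell=|t-s|^{1/2}$, and the right side becomes $C_p|t-s|^{1/4}$. Kolmogorov's criterion yields tightness and the stated H\"older exponents. The limit is reversible because $P_t$ is symmetric, and it is ergodic by part (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(iii)]
View $W^\eps$ as the sequence of Brownian motions $W^\eps(e_j)$. The pairs $(u^\eps,W^\eps)$ are tight. Let $(u,W)$ be a limit point. Then $W$ is a cylindrical Wiener process whose increments after time $s$ are independent of $(u,W)$ up to time $s$. Define $A(\varphi)$ by \eqref{weak}, and define $X_t,Y_t$ as above. The process $A(\varphi)$ is continuous, and $A^\eps(\varphi)$ converges to it jointly along the subsequence.

Let $F(u)=\langle u,\varphi\rangle$. The moment bounds show that $F\in\Dom(\mu)$ with $\EE(F)=\|\varphi\|_{L^2}^2$, and that the constant sequence $F$ converges strongly to $F$. Passing to the limit in \eqref{lz}, we obtain
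$$\E[Y_h^2]=\lim\E[(Y_h^\eps)^2]=2h\,\EE(F)-2\mu\big(F(F-P_hF)\big)=o(h)$$
as $h\to0$, by the spectral theorem. Since $Y_h-A_h(\varphi)$ has $L^2$ norm $O(h)$ and the increments are stationary, $A(\varphi)$ has zero quadratic variation.

It remains to show that $W$ is determined by $u$. Let $h=t/n$. The difference
$$\sum_{l=1}^n\Big(F(u^\eps_{lh})-P_h^\eps F(u^\eps_{(l-1)h})\Big)-\sqrt2\,W^\eps_t(\varphi)$$
is the sum of the increments of $Y^\eps$, each centered by its conditional expectation given the past. Its second moment is therefore at most $n\E[(Y^\eps_h)^2]$. Since $P^\eps_hF\to P_hF$ strongly, we may let $\eps\to0$ in this bound. Letting $n\to\infty$ then gives
$$\sqrt2\,W_t(\varphi)=\lim_{n\to\infty}\sum_{l=1}^n\Big(F(u_{lh})-P_hF(u_{(l-1)h})\Big)\quad\text{in mean square}.$$
So $W$ is adapted to $u$, and the law of $(u,W)$ does not depend on the subsequence.
\end{proof}

\section*{Appendix: The Ornstein--Uhlenbeck dynamics}

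Up to a constant change of time, the diffusions of \cite{AHRZ,AKLN} are those associated with the closure of $\int|DF|^2d\mu$, where $D$ is the Cameron--Martin gradient. The closure is the same whether one starts from $\CC$ or from cylinder functions of arbitrary continuous linear functionals on $\Omega$, since $\|\xi(k)\|_{L^2(\mu)}\le C|k|$. The corresponding regularized equation on $\Omega$ is
\begin{equation}\label{ou}
dv_t=-\big(v_t+gD\alpha_\eps(v_t)\big)\,dt+\sqrt2\,d\mathcal{W}_t,\tag{A.1}
\end{equation}
where $\mathcal W_t(x)$ is an $\R^d$-valued Brownian sheet. The map $D\alpha_\eps$ is bounded and Lipschitz from $\Omega$ to the Cameron--Martin space. So \eqref{ou} is well posed, $\mu_\eps$ is reversible, and the Dirichlet form is the closure of $\int|DF|^2d\mu_\eps$ (see \cite{RZ}).

\begin{proposition}\label{ouprop}
Let $d\le3$ and $g>0$. The stationary solutions of \eqref{ou} converge in law in $C([0,\infty)\times[0,1];\R^d)$ to the stationary Markov process associated with the closure of $\int|DF|^2d\mu$.
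\end{proposition}

\begin{proof}
Part (i) of Theorem \ref{main}, Lemma \ref{liminf} and the convergence of the semigroups used four facts about $\nabla$: its closability in $L^2(\nu_0)$, the Poincar\'e inequality, the bounds on $\chi_\eps^N$, and \eqref{proj}. The proof of Lemma \ref{nulimit} gives the first two for $D$. The third holds for $D$ because $|DF|\le|\nabla F|$. The fourth, with $D$ on both sides, follows directly from \eqref{comm}. Hence the finite-dimensional distributions converge.

For tightness, apply the time reversal argument to the functional $v\mapsto v(x)$, whose martingale part is $\sqrt2\,\mathcal W_t(x)$. It gives $\|v_t(x)-v_s(x)\|_p\le C_p|t-s|^{1/2}$. The spatial bound is unchanged, and Kolmogorov's criterion applies.
\end{proof}

We close with a comment on the conjecture. By \eqref{hess}, the drift $\partial_x^2u-\nabla V(u)$ is dissipative in $L^2$. So the smoothed part of the interaction does not separate two solutions driven by the same noise. The difficulty lies entirely with $R_\eps$, which we have estimated but never differentiated. A pathwise result seems to require space-time bounds on the second derivative of self-intersection local time along the string. The moment method of \cite{JM} may provide these if a space-time version of Lemma \ref{lnd} can be found.

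\end{document}
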